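\documentclass[11pt,a4paper]{amsart}
\usepackage{a4wide,amssymb,enumitem,mathtools}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\IP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\trace}{Tr}
\DeclareMathOperator{\rank}{rank}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\inpro}[2]{\langle #1,#2\rangle}
\newcommand{\norm}[2][{}]{\|#2\|_{#1}}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{proofpart}{Part}
\makeatletter
\@addtoreset{proofpart}{lemma}
\makeatother
\theoremstyle{definition}
\newtheorem{assumption}[lemma]{Assumption}
\newtheorem{example}[lemma]{Example}

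\title[The critical exponent for uniqueness in law]{SPDEs with H\"older continuous noise covariance and the critical exponent for uniqueness in law}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
This paper determines how much H\"older regularity a nondegenerate, state dependent noise covariance needs for a parabolic SPDE to have a unique law. The equations are posed in a Hilbert space and driven by a cylindrical Wiener process. No diagonal, local or trace class structure is imposed. If the eigenvalues of the linear part grow like $j^{1/\nu}$ with $\nu<1$, and regularity is measured in the operator norm, then uniqueness in law holds for every exponent above $\nu$ and can fail for every exponent below $\nu$. For the stochastic heat equation on an interval the critical exponent is thus $1/2$, whereas earlier results of this generality required an exponent above $3/4$. The critical exponent is also found for Schatten norms. The proof rests on a dimension-free Schauder estimate, which is derived from bridge processes with a scalar observation noise.
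\end{abstract}

\maketitle

\section{Introduction}

In stochastic models of transport, population growth and phase separation, the intensity of the noise often depends on the state of the system. The dependence need be neither local nor Lipschitz continuous. Before such a model is simulated or fitted to data, one would like to know that it determines a probability law. In finite dimensions, the theorem of Stroock and Varadhan \cite{SV79} guarantees this if the drift is bounded and the covariance is bounded, continuous and nondegenerate. What should replace this theorem for stochastic partial differential equations (SPDEs) is a long-standing question.

We study it for equations of the form
\begin{equation}
\label{eq:spde}
\dd X(t)+AX(t)\dd t=F(X(t))\dd t+Q(X(t))^{\frac12}\dd W(t),\quad t\in(0,T],\qquad X(0)=x,
\end{equation}
in a Hilbert space $H$. Here $A$ is self-adjoint and positive definite, $W$ is a cylindrical Wiener process, $F$ is bounded and measurable, and the covariance operators $Q(x)$ are uniformly bounded from above and below. The model case is the stochastic heat equation with space-time white noise, where $H=L^2(0,1)$ and $A=-\partial^2/\partial\xi^2$ with Dirichlet boundary conditions. We ask for which $\alpha$ the condition
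\begin{equation}
\label{eq:holder-intro}
\norm[\cL(H)]{Q(x)-Q(y)}\le L\norm{x-y}^\alpha,\qquad x,y\in H,
\end{equation}
implies uniqueness in law.

Most earlier results need more structure than~\eqref{eq:holder-intro}. Zambotti \cite{Z00} treats H\"older continuous trace class perturbations of a constant covariance. Athreya, Bass, Gordina and Perkins \cite{ABGP06} impose summability conditions on H\"older norms of the matrix entries of $Q$. Bass and Perkins \cite{BP12} consider the heat equation with a nonlocal multiplicative coefficient. They allow exponents above $1/2$, but the coefficient has to be smooth in space and to depend only weakly on the high Fourier modes. For general operator valued coefficients, the best result known to us is due to Han \cite{H22}. It uses the generalized couplings of \cite{KS20} and, for the heat equation, requires $\alpha>3/4$.

A parallel theory concerns pointwise coefficients $g(X(t,\xi))$. For these, pathwise uniqueness holds if $g$ is H\"older continuous with exponent above $3/4$ \cite{MP11}, and there are counterexamples below $3/4$ in which $g$ has a zero \cite{MMP14}. For nondegenerate $g$, Han recently proved uniqueness in law for exponents above $2/3$ \cite{H26a} and then for all positive exponents \cite{H26b}. A nonconstant pointwise coefficient does not satisfy~\eqref{eq:holder-intro}, so neither setting contains the other. Together with the finite-dimensional theory, \cite{H26b} might suggest that any $\alpha>0$ suffices in~\eqref{eq:holder-intro} as well.

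We show that this is false and we find the critical exponent. Suppose that the eigenvalues of $A$ grow like $j^{1/\nu}$ for some $\nu\in(0,1)$. Then~\eqref{eq:holder-intro} implies uniqueness in law if $\alpha>\nu$ (Theorem~\ref{thm:uniqueness}). For every $\alpha<\nu$, there is a covariance that satisfies~\eqref{eq:holder-intro} and is arbitrarily close to the identity, but for which uniqueness fails from every initial value (Theorem~\ref{thm:nonuniqueness}). For the heat equation, $\nu=1/2$. If the operator norm in~\eqref{eq:holder-intro} is replaced by the Schatten norm of order $q\ge2$, the critical exponent becomes $\nu(1-2/q)$. In particular, every positive exponent suffices in the Hilbert--Schmidt norm. We do not decide what happens at the critical exponent itself, and we do not address pathwise uniqueness.

Our method has formal parallels with the work of di Nunno, Ortiz-Latorre and Petersson \cite{DOP23} on linear SPDE bridges with observation noise. They condition a Gaussian process $X$ on a noisy observation $O=y$ by making sense of the formula
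\begin{equation}
\label{eq:bridge-intro}
X-\Cov(X,O)\Cov(O)^{-1}(O-y).
\end{equation}
The observation noise provides bounds on $\Cov(O)^{-1}$ that are uniform over finite-dimensional subspaces, and a factorization turns operator norm bounds into radonifying ones. We apply~\eqref{eq:bridge-intro} to spectral approximations of~\eqref{eq:spde}, which are not Gaussian. The observation noise is chosen so that $O$ is nevertheless Gaussian and the correction in~\eqref{eq:bridge-intro} has a prescribed direction. Resampling $y$ then gives regularity of the transition semigroup along each line. A factorization through the bounded functions turns these one-dimensional estimates into Hilbert--Schmidt bounds on the Hessian. This step replaces the number of relevant modes by its square root, which is what leads to the sharp exponent.

Some further ingredients are known from other contexts. Our factorization lemma is a form of the little Grothendieck theorem, see \cite{P12}. Schauder estimates by finite differences go back to \cite{B69}. Estimates in selected directions appear in \cite{DK11} and dimension-free constants in \cite{KP17}. Hilbert--Schmidt bounds on the Hessian for a constant covariance are found in \cite{PZ00}. The counterexample follows the principle of \cite{BK93}, where a bias is passed on through a hierarchy of ever larger samples.

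Section~\ref{sec:preliminaries} contains notation and assumptions. In Section~\ref{sec:bridges} we discretize the equation in space and construct the bridges. They are used in Section~\ref{sec:schauder} to prove the Schauder estimate. Uniqueness is deduced in Section~\ref{sec:uniqueness}, along with a weak convergence rate for the discretization, and Section~\ref{sec:nonuniqueness} contains the counterexample. A standard compactness argument is recalled in the appendix.

We write $a\lesssim b$ if $a\le Cb$ for a constant $C$, and $a\asymp b$ if also $b\lesssim a$. In Sections~\ref{sec:bridges}--\ref{sec:uniqueness}, such constants depend only on $T$ and the parameters of Assumptions~\ref{ass:A} and~\ref{ass:Q}. In particular, they never depend on the dimension of the discretization.

\section{Preliminaries}
\label{sec:preliminaries}

\subsection{Operators and function spaces}

All Hilbert spaces are real and separable. For such a space $U$, we denote by $\cL(U)$ the bounded linear operators on $U$ and by $\Sigma^+(U)$ the symmetric positive semidefinite ones. For $q\in[1,\infty)$, the Schatten norm $\norm[\cL_q]{B}$ is the $\ell^q$ norm of the singular values of $B$, and $\norm[\cL_\infty]{B}$ is the operator norm. Thus $\cL_1$ and $\cL_2$ refer to the trace and Hilbert--Schmidt norms. If $q\in[2,\infty]$ and $1/p+1/q=1$, then H\"older's inequality gives
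\begin{equation}
\label{eq:schatten}
|\trace(B_1B_2)|\le\norm[\cL_q]{B_1}\norm[\cL_p]{B_2},\qquad \norm[\cL_p]{B}\le(\rank B)^{\frac12-\frac1q}\norm[\cL_2]{B}.
\end{equation}

For a function $f$ on $U$, $\norm[\infty]{f}$ is the supremum norm and
\begin{equation*}
[f]_\gamma:=\sup_{x\ne y}\frac{|f(x)-f(y)|}{\norm{x-y}^\gamma},\qquad\gamma\in[0,1).
\end{equation*}
Note that $[f]_0\le2\norm[\infty]{f}$. If $U$ is finite-dimensional, $\cC_b^\infty(U)$ and $\cC_b^\infty(U,U)$ consist of the smooth real and $U$-valued functions that are bounded along with each of their derivatives. For real $f$, we write $Df$ for the gradient and $D^2f$ for the Hessian.

\subsection{Functional analytic framework}

Let $(H,\inpro{\cdot}{\cdot},\norm{\cdot})$ be an infinite-dimensional Hilbert space and let $A$ be a self-adjoint, positive definite operator on $H$ with compact inverse. Its eigenvalues are $0<\lambda_1\le\lambda_2\le\cdots$, with orthonormal eigenbasis $(e_j)_{j=1}^\infty$. We set $S(t):=e^{-tA}$ and write $P_N$ for the orthogonal projection onto $V_N:=\mathrm{span}\{e_1,\dots,e_N\}$.

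\begin{assumption}
\label{ass:A}
There are $\nu\in(0,1)$ and $C_A<\infty$ such that $\#\{j:\lambda_j\le\lambda\}\le C_A\lambda^\nu$ for all $\lambda>0$.
\end{assumption}

By summing over dyadic ranges of eigenvalues, we obtain for each $s>\nu$ that
\begin{equation}
\label{eq:tail}
\sum_{j:\lambda_j\ge\lambda}\lambda_j^{-s}\le C_s\lambda^{\nu-s},\qquad\lambda>0.
\end{equation}

\begin{assumption}
\label{ass:Q}
There are $q\in[2,\infty]$, $\alpha\in(0,1)$, $\kappa\in(0,1]$ and $L<\infty$ such that the mapping $Q\colon H\to\Sigma^+(H)$ satisfies, for all $x,y\in H$,
\begin{enumerate}[label=(\roman*)]
\item $\kappa I\le Q(x)\le\kappa^{-1}I$ and
\item $\norm[\cL_q]{Q(x)-Q(y)}\le L\norm{x-y}^\alpha$.
\end{enumerate}
\end{assumption}

From now on, $p\in[1,2]$ is the conjugate exponent of $q$ and
\begin{equation*}
\alpha_*:=\nu\Big(1-\frac2q\Big),\qquad\eta:=\frac{\alpha-\alpha_*}{2}.
\end{equation*}

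Let $F\colon H\to H$ be bounded and Borel measurable. A weak solution of~\eqref{eq:spde} consists of a filtered probability space $(\Omega,\cF,(\cF_t)_{t\in[0,T]},\IP)$, a cylindrical $(\cF_t)$-Wiener process $W$ with covariance $I$, and a continuous adapted $H$-valued process $X$ such that
\begin{equation*}
X(t)=S(t)x+\int_0^tS(t-s)F(X(s))\dd s+\int_0^tS(t-s)Q(X(s))^{\frac12}\dd W(s)
\end{equation*}
for all $t\in[0,T]$. The stochastic integral exists by~\eqref{eq:tail}, see \cite{DPZ14}. Uniqueness in law means that all weak solutions with the same initial value induce the same measure on $\cC([0,T],H)$.

\begin{example}
Let $A$ be the negative Dirichlet Laplacian on $H=L^2(0,1)$, so that $\nu=1/2$. Let $g\colon H\to L^\infty(0,1)$ be $\alpha$-H\"older continuous with values between two positive constants, and let $Q(x)$ be multiplication by $g(x)^2$. Then Assumption~\ref{ass:Q} holds with $q=\infty$, and $\alpha_*=1/2$. For instance, we may take
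\begin{equation*}
g(x)(\xi)=\varphi\Big(\xi,\int_0^1k(\xi,\upsilon)x(\upsilon)\dd\upsilon,\norm{x}\Big),
\end{equation*}
where $\sup_\xi\norm{k(\xi,\cdot)}<\infty$ and $\varphi$ is measurable and uniformly $\alpha$-H\"older continuous in its last two arguments. No regularity in $\xi$ is needed. If $A$ is instead the square of the Dirichlet Laplacian on a bounded domain in $\R^d$, $d\le3$, then Weyl's law gives $\nu=d/4$. In both cases $\lambda_j\asymp j^{1/\nu}$.
\end{example}

\section{Bridges with observation noise for the spectral approximation}
\label{sec:bridges}

In this section we introduce a smooth spectral approximation of~\eqref{eq:spde} with $F=0$, and we use bridges to represent its transition semigroup along a line. Assumptions~\ref{ass:A} and~\ref{ass:Q} are in force here and in the next section.

Fix $N\in\N$ and write $V:=V_N$. Let $\rho_N$ be a smooth probability density on $V$, supported in the ball of radius $\epsilon_N:=\lambda_{N+1}^{-(1-\nu)/2}$ about the origin, and set
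\begin{equation*}
Q_N(z):=\int_VP_NQ(z-w)|_V\,\rho_N(w)\dd w\in\Sigma^+(V),\qquad z\in V.
\end{equation*}
Then $Q_N$ satisfies Assumption~\ref{ass:Q} on $V$ with the same parameters as $Q$, and
\begin{equation}
\label{eq:QN-error}
\norm[\cL_q]{Q_N(P_Nz)-P_NQ(z)|_V}\le L\big(\norm{(I-P_N)z}+\epsilon_N\big)^\alpha,\qquad z\in H.
\end{equation}
Moreover, $Q_N^{1/2}$ is smooth with bounded derivatives. For $x\in V$, let $X_N^x$ solve
\begin{equation*}
\dd X_N^x(t)+AX_N^x(t)\dd t=Q_N(X_N^x(t))^{\frac12}\dd W_N(t),\qquad X_N^x(0)=x,
\end{equation*}
where $W_N$ is a standard Wiener process in $V$. We set $\cP^N_tf(x):=\E[f(X_N^x(t))]$ for real or $V$-valued $f$. Until the end of Section~\ref{sec:schauder}, we abbreviate these to $X^x$ and $\cP_t$.

For $f\in\cC_b^\infty(V)$ we write
\begin{equation*}
u(t,x):=\cP_tf(x),\qquad m_f(t):=\sup_{x\in V}\norm[\cL_p]{D^2u(t,x)}.
\end{equation*}
We need some classical facts about nondegenerate equations with smooth coefficients, see \cite[Chapter~1]{C01} and \cite{EL94}. The solution $X^x$ is mean square differentiable in $x$. We have $u(t)\in\cC_b^\infty(V)$, with spatial derivatives that are jointly continuous and bounded on bounded time intervals, and
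\begin{equation*}
\partial_tu(t,x)=\tfrac12\trace\big(Q_N(x)D^2u(t,x)\big)-\inpro{Ax}{Du(t,x)}.
\end{equation*}
Finally, there is a constant $C_N$, which does depend on $N$, such that
\begin{equation}
\label{eq:qualitative}
t^{\frac12}\norm[\infty]{Du(t)}+t\,m_f(t)\le C_N\norm[\infty]{f},\qquad t\in(0,1].
\end{equation}

\begin{lemma}
\label{lem:ito}
Let $Y$ be a continuous adapted $V$-valued process with $\dd Y+AY\dd r=\dd M$, where $M$ is a continuous martingale whose quadratic variation has a bounded $\Sigma^+(V)$-valued density $R$. Then, for $0\le r_0\le r_1\le s$,
\begin{align*}
u(s-r_0,Y(r_0))&=\E\big[u(s-r_1,Y(r_1))\,\big|\,\cF_{r_0}\big]\\
&\quad+\frac12\E\Big[\int_{r_0}^{r_1}\trace\big((Q_N(Y(r))-R(r))D^2u(s-r,Y(r))\big)\dd r\,\Big|\,\cF_{r_0}\Big].
\end{align*}
\end{lemma}
\begin{proof}
Apply It\^o's formula to $u(s-r,Y(r))$ and use the equation for $u$. The terms containing $A$ cancel. The stochastic integral is a martingale since $Du$ and $R$ are bounded.
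\end{proof}

For $w\in V$, the process $Y=X^x+S(\cdot)w$ has this form with $R=Q_N(X^x)$. By~\eqref{eq:schatten}, we therefore have for $0\le h\le s$ that
\begin{equation}
\label{eq:translation}
\big|u(s,x+w)-\E\big[u(s-h,X^x(h)+S(h)w)\big]\big|\le\frac L2\norm{w}^\alpha\int_{s-h}^sm_f(r)\dd r.
\end{equation}

We now construct the bridges. Fix a unit vector $v\in V$ and let
\begin{equation*}
\tau(r):=\kappa\int_0^r\norm{S(\sigma)v}^{-2}\dd\sigma\ge\kappa r,\qquad b(r):=\tau'(r)\,Q_N(X^x(r))^{-\frac12}S(r)v.
\end{equation*}
Since $Q_N\ge\kappa I$, we have $\norm{b(r)}^2\le\tau'(r)$. With a real Wiener process $B$ independent of $W_N$, we may thus define the observation and its noise by
\begin{equation*}
O(r):=\int_0^r\inpro{b(\sigma)}{\mathrm{d}W_N(\sigma)}+Z(r),\qquad Z(r):=\int_0^r\big(\tau'(\sigma)-\norm{b(\sigma)}^2\big)^{\frac12}\dd B(\sigma).
\end{equation*}
With this choice, the quadratic covariations
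\begin{equation}
\label{eq:brackets}
\dd[O,O](r)=\tau'(r)\dd r,\qquad\dd[X^x,O](r)=\tau'(r)S(r)v\dd r
\end{equation}
are deterministic. Hence $O(r)$ is a centered Gaussian random variable with variance $\tau(r)$, and $\Cov(X^x(r),O(r))=\tau(r)S(r)v$. Formula~\eqref{eq:bridge-intro} becomes
\begin{equation}
\label{eq:bridge}
X^{x,y}(r):=X^x(r)-(O(r)-y)S(r)v,\qquad y\in\R.
\end{equation}

\begin{remark}
If $Q$ is constant, $X^{x,y}(r)$ has the law of $X^x(r)$ given $O(r)=y$. We neither claim nor use this for general $Q$. What we use is that the drift and the quadratic variation keep their form when $y$ is replaced by an independent copy of the observation.
\end{remark}

\begin{proposition}
\label{prop:line}
Let $x\in V$, let $v\in V$ be a unit vector, and let $0<h\le s$ and $\gamma\in\{0,\alpha\}$. There are smooth functions $\phi$ and $\phi_r$, $r\in(0,h]$, on $\R$ such that
\begin{equation}
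\label{eq:line}
u(s,x+\theta v)=u(s,x)+\phi(\theta)+\int_0^h\phi_r(\theta)\dd r
\end{equation}
for all $\theta\in\R$ and, for $k\in\{0,1,2,3\}$,
\begin{equation}
\label{eq:line-bounds}
\begin{split}
|\phi^{(k)}(\theta)|&\lesssim[u(s-h)]_\gamma\,\tau(h)^{-\frac k2}\big(|\theta|+\tau(h)^{\frac12}\big)^\gamma,\\
|\phi_r^{(k)}(\theta)|&\lesssim m_f(s-r)\,\tau(r)^{-\frac k2}\big(|\theta|+\tau(r)^{\frac12}\big)^\alpha.
\end{split}
\end{equation}
For $k\ge1$, these bounds also hold with $h$ and $r$ in place of $\tau(h)$ and $\tau(r)$.
\end{proposition}
\begin{proof}
Let $\tilde O(r):=\int_0^r\tau'(\sigma)^{1/2}\dd\tilde B(\sigma)$, where $\tilde B$ is a real Wiener process independent of $(W_N,B)$. Insert $y=\theta+\tilde O(r)$ in~\eqref{eq:bridge} and call the result $Y(r)$. Then $Y(0)=x+\theta v$ and
\begin{equation*}
\dd Y+AY\dd r=Q_N(X^x)^{\frac12}\dd W_N-S(r)v\dd O+S(r)v\dd\tilde O.
\end{equation*}
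By~\eqref{eq:brackets}, the quadratic variation of the right hand side has density
\begin{equation*}
Q_N(X^x(r))+(-2+1+1)\,\tau'(r)\,S(r)v\otimes S(r)v=Q_N(X^x(r)).
\end{equation*}
We apply Lemma~\ref{lem:ito} with $r_0=0$ and $r_1=h$, use that $\E[u(s-h,X^x(h))]=u(s,x)$, and integrate out $\tilde O$, which is independent of $(X^x,O)$. With $g_\tau$ denoting the centered Gaussian density of variance $\tau$, this gives~\eqref{eq:line} with $\phi=g_{\tau(h)}*\psi$ and $\phi_r=g_{\tau(r)}*\psi_r$, where
\begin{align*}
\psi(y)&:=\E\big[u(s-h,X^{x,y}(h))-u(s-h,X^x(h))\big],\\
\psi_r(y)&:=\tfrac12\E\big[\trace\big((Q_N(X^{x,y}(r))-Q_N(X^x(r)))D^2u(s-r,X^{x,y}(r))\big)\big].
\end{align*}
We have $\norm{X^{x,y}(r)-X^x(r)}\le|O(r)-y|$ and $\E|O(r)-y|\le|y|+\tau(r)^{1/2}$. By Jensen's inequality and~\eqref{eq:schatten},
\begin{equation*}
|\psi(y)|\le[u(s-h)]_\gamma\big(|y|+\tau(h)^{\frac12}\big)^\gamma,\qquad|\psi_r(y)|\le\tfrac L2m_f(s-r)\big(|y|+\tau(r)^{\frac12}\big)^\alpha.
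\end{equation*}
Now~\eqref{eq:line-bounds} follows by letting the derivatives fall on the Gaussian density. For $k\ge1$, its right hand sides are decreasing in $\tau$, so the last claim follows from $\tau(r)\ge\kappa r$.
\end{proof}

\section{Dimension-free Schauder estimates}
\label{sec:schauder}

The goal of this section is a bound on $m_f$ that is integrable in time and independent of $N$. We first derive two lemmas in which $m_f$ appears on the right hand side. These terms are later absorbed on a short time interval.

For $f\in\cC_b^\infty(V)$, $t\in(0,1]$ and $\gamma\in\{0,\alpha\}$, we write
\begin{equation*}
K=K_\gamma(f,t):=\sup_{s\in[t/4,t]}\Big(t^{-1-\frac{\alpha-\gamma}2}[u(s)]_\gamma+m_f(s)\Big)<\infty.
\end{equation*}
The first lemma shows that the gradient is small in the high modes and that it almost commutes with the semigroup.

\begin{lemma}
\label{lem:gradient}
The following two statements hold for all $x\in V$.
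\begin{enumerate}[label=(\roman*)]
\item\label{it:high} Let $s\in[t/2,t]$ and $\lambda\ge0$. If $v\in V$ is a unit vector in the span of $\{e_j:\lambda_j\ge\lambda\}$, then
\begin{equation*}
|\inpro{Du(s,x)}{v}|\lesssim K\min(t,1/\lambda)^{\frac{1+\alpha}2}.
\end{equation*}
\item\label{it:commutator} If $t/2\le s-h<s\le t$, then
\begin{equation*}
\big\|Du(s,x)-S(h)\cP_h\big(Du(s-h)\big)(x)\big\|\lesssim Kh^{\frac{1+\alpha}2}.
\end{equation*}
\end{enumerate}
\end{lemma}
\begin{proof}
In the first two parts, $s\in[t/2,t]$ and Proposition~\ref{prop:line} is applied with $h=t/4$, so that all times involved belong to $[t/4,t]$. Since $|\phi_r'(\theta)|\lesssim Kr^{-1/2}(|\theta|+r^{1/2})^\alpha$, we may differentiate~\eqref{eq:line} once under the integral sign.

\begin{proofpart}
For $v$ as in~\ref{it:high}, Jensen's inequality gives $\tau(r)\ge\kappa\int_0^re^{2\lambda\sigma}\dd\sigma\ge\kappa re^{\lambda r}$. With $c:=(1-\alpha)/2$, we obtain from~\eqref{eq:line-bounds} at $\theta=0$ that
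\begin{equation*}
|\inpro{Du(s,x)}{v}|\lesssim Kt^{\frac{1+\alpha}2}e^{-c\lambda t/4}+K\int_0^{t/4}r^{\frac{\alpha-1}2}e^{-c\lambda r}\dd r\lesssim K\min(t,1/\lambda)^{\frac{1+\alpha}2}.
\end{equation*}
\end{proofpart}

\begin{proofpart}
Next, we show that for $w\in V$ with $\norm{w}\le t^{1/2}$,
\begin{equation}
\label{eq:symmetric}
|u(s,x+w)-u(s,x-w)-2\inpro{Du(s,x)}{w}|\lesssim K\norm{w}^{2+\alpha}.
\end{equation}
Write $w=\ell v$ with $\norm{v}=1$ and $\ell>0$. For a smooth function $\varphi$ on $\R$, let $\Delta\varphi:=\varphi(\ell)-\varphi(-\ell)-2\ell\varphi'(0)$. By Taylor's formula,
\begin{equation*}
|\Delta\varphi|\le4\min\Big(\ell\sup_{|\theta|\le\ell}|\varphi'(\theta)|,\ \ell^3\sup_{|\theta|\le\ell}|\varphi'''(\theta)|\Big).
\end{equation*}
The second alternative gives $|\Delta\phi|\lesssim K\ell^3t^{(\alpha-1)/2}\le K\ell^{2+\alpha}$. For $\phi_r$, we use the first alternative if $r\le\ell^2$ and the second otherwise. Since $\alpha<1$,
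\begin{equation*}
\int_0^{t/4}|\Delta\phi_r|\dd r\lesssim K\ell^{1+\alpha}\int_0^{\ell^2}r^{-\frac12}\dd r+K\ell^3\int_{\ell^2}^\infty r^{\frac{\alpha-3}2}\dd r\lesssim K\ell^{2+\alpha}.
\end{equation*}
In view of~\eqref{eq:line}, this proves~\eqref{eq:symmetric}.
\end{proofpart}

\begin{proofpart}
Let $s$ and $h$ be as in~\ref{it:commutator} and let $\norm{w}=h^{1/2}$. Consider the four numbers
\begin{gather*}
2\inpro{Du(s,x)}{w},\qquad u(s,x+w)-u(s,x-w),\\
\E\big[u(s-h,X^x(h)+S(h)w)-u(s-h,X^x(h)-S(h)w)\big],\\
2\E\big[\inpro{Du(s-h,X^x(h))}{S(h)w}\big].
\end{gather*}
Each differs from the next by at most a constant times $Kh^{1+\alpha/2}$. This follows, in turn, from~\eqref{eq:symmetric} at time $s$, from~\eqref{eq:translation} with $\pm w$, and from~\eqref{eq:symmetric} at time $s-h$ with $S(h)w$ in place of $w$. We compare the first number with the last, divide by $2h^{1/2}$ and take the supremum over $w$ to obtain~\ref{it:commutator}.\qedhere
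\end{proofpart}
\end{proof}

For $t\in(0,1]$, let
\begin{equation*}
\Gamma(t):=\sup\big\{h^{\frac12}\norm[\infty]{D\cP_hf}:h\in(0,t],\ f\in\cC_b^\infty(V),\ \norm[\infty]{f}\le1\big\},
\end{equation*}
which is finite by~\eqref{eq:qualitative}. If $g$ is $V$-valued, the adjoint of the Jacobian $D\cP_hg(x)$ factors as $\cJ^1\cJ^0$. Here $\cJ^0w:=\inpro{g(\cdot)}{w}$ maps $V$ into the bounded functions, and $\cJ^1f:=D\cP_hf(x)$ maps back into $V$. The second lemma bounds the Hilbert--Schmidt norm of the product by the operator norms of the factors. This is the little Grothendieck theorem, and we include a proof that stays within the smooth functions.

\begin{lemma}
\label{lem:factorization}
For all $g\in\cC_b^\infty(V,V)$, $x\in V$ and $0<h\le t\le1$,
\begin{equation*}
\norm[\cL_2]{D\cP_hg(x)}\le e^{\frac12}\,\Gamma(t)\,h^{-\frac12}\norm[\infty]{g}.
\end{equation*}
\end{lemma}
\begin{proof}
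We may assume that $\norm[\infty]{g}=1$. Let $\xi=\sum_{j=1}^N\xi_je_j$ be a standard Gaussian vector in $V$ and set
\begin{equation*}
f_\xi(z):=e^{\norm{g(z)}^2/2}\sin\inpro{g(z)}{\xi},\qquad z\in V.
\end{equation*}
Then $f_\xi\in\cC_b^\infty(V)$ and $\norm[\infty]{f_\xi}\le e^{1/2}$. Gaussian integration by parts gives $\E[\xi_jf_\xi(z)]=\inpro{g(z)}{e_j}$. Hence $\cJ^1\cJ^0e_j=\E[\xi_j\cJ^1f_\xi]$, by dominated convergence. Since $\xi_1,\dots,\xi_N$ are orthonormal, Bessel's inequality, applied to each coordinate of $\cJ^1f_\xi$, yields
\begin{equation*}
\sum_{j=1}^N\norm{\cJ^1\cJ^0e_j}^2\le\E\big[\norm{\cJ^1f_\xi}^2\big]\le e\,\Gamma(t)^2h^{-1}.\qedhere
\end{equation*}
\end{proof}

The growth of the eigenvalues enters when the two lemmas are combined.

\begin{proposition}
\label{prop:hessian}
If $\alpha>\alpha_*$, then for all $f\in\cC_b^\infty(V)$, $t\in(0,1]$ and $\gamma\in\{0,\alpha\}$,
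\begin{equation*}
m_f(t)\lesssim t^\eta\,\Gamma(t)\,K_\gamma(f,t).
\end{equation*}
\end{proposition}
\begin{proof}
Let $\Pi_0$ be the spectral projection of $A|_V$ for the interval $(0,2/t)$, and let $\Pi_n$, $n\ge1$, be the one for $[2^n/t,2^{n+1}/t)$. Fix $n\ge0$. For $k\ge0$, set $h_k:=2^{-n-k-1}t$ and
\begin{equation*}
U_k:=\cP_{h_k}\big(S(h_k)\Pi_nDu(t-h_k)\big)\in\cC_b^\infty(V,V).
\end{equation*}
Since $D^2u$ is bounded and continuous and $D_xX^x(h)\to I$ in mean square as $h\to0$,
\begin{equation*}
DU_k(x)=S(h_k)\Pi_n\E\big[D^2u(t-h_k,X^x(h_k))D_xX^x(h_k)\big]\to\Pi_nD^2u(t,x)
\end{equation*}
as $k\to\infty$.

By Lemma~\ref{lem:gradient}\ref{it:high}, used with $\lambda=0$ if $n=0$ and with $\lambda=2^n/t$ otherwise, we have $\norm[\infty]{\Pi_nDu(t-h_0)}\lesssim Kh_0^{(1+\alpha)/2}$. For $k\ge1$, the identity $h_{k-1}=2h_k$ and the semigroup properties give $U_k-U_{k-1}=\cP_{h_k}G_k$, where
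\begin{equation*}
G_k:=S(h_k)\Pi_n\Big(Du(t-h_k)-S(h_k)\cP_{h_k}\big(Du(t-2h_k)\big)\Big).
\end{equation*}
As $t-2h_k\ge t/2$, Lemma~\ref{lem:gradient}\ref{it:commutator} shows that $\norm[\infty]{G_k}\lesssim Kh_k^{(1+\alpha)/2}$. We apply Lemma~\ref{lem:factorization} to $U_0$ and to each difference, and find that
\begin{equation*}
\norm[\cL_2]{\Pi_nD^2u(t,x)}\lesssim\Gamma(t)K\sum_{k=0}^\infty h_k^{\frac\alpha2}\lesssim\Gamma(t)K(2^{-n}t)^{\frac\alpha2}.
\end{equation*}
By Assumption~\ref{ass:A}, $\rank\Pi_n\lesssim(2^{-n}t)^{-\nu}$. Since $\nu(1/2-1/q)=\alpha_*/2$, it follows from~\eqref{eq:schatten} that
\begin{equation*}
\norm[\cL_p]{D^2u(t,x)}\le\sum_{n=0}^\infty\norm[\cL_p]{\Pi_nD^2u(t,x)}\lesssim\Gamma(t)K\sum_{n=0}^\infty(2^{-n}t)^\eta.
\end{equation*}
The last sum is a constant times $t^\eta$, because $\eta>0$.
\end{proof}

\begin{theorem}
\label{thm:schauder}
Let Assumptions~\ref{ass:A} and~\ref{ass:Q} hold with $\alpha>\alpha_*$. There is a constant $C<\infty$ such that for all $N\in\N$, $f\in\cC_b^\infty(V_N)$, $x\in V_N$ and $t\in(0,T]$,
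\begin{equation*}
\norm{D\cP_t^Nf(x)}\le Ct^{-\frac12}\norm[\infty]{f}\qquad\text{and}\qquad\norm[\cL_p]{D^2\cP_t^Nf(x)}\le Ct^{\eta-1}[f]_\alpha.
\end{equation*}
\end{theorem}
\begin{proof}
We use Proposition~\ref{prop:hessian} first with $\gamma=0$ and then with $\gamma=\alpha$.

\begin{proofpart}
For $t\in(0,1]$, let
\begin{equation*}
\Lambda(t):=\sup\big\{s^{1+\frac\alpha2}m_f(s):s\in(0,t],\ f\in\cC_b^\infty(V),\ \norm[\infty]{f}\le1\big\}.
\end{equation*}
By~\eqref{eq:qualitative}, $\Lambda$ is finite and $\Lambda(t)\to0$ as $t\to0$. Since $\cP_sf=\cP_{s/2}(\cP_{s/2}f)$ and $\norm[\infty]{\cP_{s/2}f}\le\norm[\infty]{f}$, we also have
\begin{equation}
\label{eq:doubling}
\Lambda(t)\le2^{1+\frac\alpha2}\Lambda(t/2)\le3\Lambda(t/2).
\end{equation}
If $\norm[\infty]{f}\le1$ and $s\le t$, then $K_0(f,s)\lesssim s^{-1-\alpha/2}(1+\Lambda(t))$. Lemma~\ref{lem:gradient}\ref{it:high} with $\lambda=0$ and Proposition~\ref{prop:hessian} therefore give
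\begin{equation}
\label{eq:bootstrap}
\Gamma(t)\le C_0(1+\Lambda(t)),\qquad\Lambda(t)\le C_0t^\eta(1+\Lambda(t))^2,
\end{equation}
with $C_0$ independent of $N$. Choose $t_0\in(0,1]$, independently of $N$, such that $16C_0t_0^\eta\le1$. If $t\le t_0$ and $\Lambda(t/2)\le1$, then $\Lambda(t)\le3$ by~\eqref{eq:doubling}, and hence $\Lambda(t)\le1$ by~\eqref{eq:bootstrap}. Since $\Lambda(2^{-k}t_0)\le1$ for some $k$, which may depend on $N$, induction shows that $\Lambda(t_0)\le1$. Thus $\Gamma(t_0)\le2C_0$. This is the first claim for $t\le t_0$. For larger $t$, we write $\cP_t=\cP_{t_0}\cP_{t-t_0}$.
\end{proofpart}

\begin{proofpart}
Fix $f$ and $t_1\in(0,t_0]$, and let $\Theta:=\sup_{t\in(0,t_1]}t^{1-\eta}m_f(t)$. This is finite because $f\in\cC_b^\infty(V)$. From~\eqref{eq:translation} with $h=s$, we obtain
\begin{equation}
\label{eq:holder-propagation}
[u(s)]_\alpha\le[f]_\alpha+\frac L2\int_0^sm_f(r)\dd r\lesssim[f]_\alpha+t_1^\eta\Theta,\qquad s\le t_1.
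\end{equation}
Hence $K_\alpha(f,t)\lesssim t^{-1}([f]_\alpha+t_1^\eta\Theta)$ for $t\le t_1$. By Proposition~\ref{prop:hessian} and the bound on $\Gamma(t_0)$,
\begin{equation*}
\Theta\le C_1\big([f]_\alpha+t_1^\eta\Theta\big),
\end{equation*}
with $C_1$ independent of $N$, $f$ and $t_1$. We choose $t_1$ such that $C_1t_1^\eta\le1/2$ and obtain the second claim for $t\le t_1$. Now~\eqref{eq:holder-propagation} gives $[\cP_tf]_\alpha\lesssim[f]_\alpha$ for $t\le t_1$, and by iteration for $t\le T$. Writing $\cP_t=\cP_{t_1}\cP_{t-t_1}$ for $t>t_1$ completes the proof.\qedhere
\end{proofpart}
\end{proof}

\section{Uniqueness in law above the critical exponent}
\label{sec:uniqueness}

We now compare an arbitrary weak solution of~\eqref{eq:spde} with the spectral approximation. Theorem~\ref{thm:schauder} allows us to do so without knowing that the solution is a Markov process.

\begin{theorem}
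\label{thm:uniqueness}
Let Assumptions~\ref{ass:A} and~\ref{ass:Q} hold with $\alpha>\nu(1-2/q)$, and let $F\colon H\to H$ be bounded and Borel measurable. Then, for every $x\in H$, equation~\eqref{eq:spde} has a weak solution $X$, and it is unique in law. If $F=0$, there is moreover a constant $C<\infty$ such that
\begin{equation*}
\sup_{t\in[0,T]}\big|\E[f(X(t))]-\E[f(X_N^{P_Nx}(t))]\big|\le C[f]_\alpha\Big(\norm{(I-P_N)x}+\lambda_{N+1}^{-\frac{1-\nu}2}\Big)^\alpha
\end{equation*}
for all $x\in H$, $N\in\N$ and all bounded, $\alpha$-H\"older continuous $f\colon H\to\R$.
\end{theorem}
\begin{proof}
We treat the case $F=0$ in the first two parts and add the drift in the third.

\begin{proofpart}
Let $X$ be any weak solution and write $d_N:=\norm{(I-P_N)x}+\epsilon_N$. By the It\^o isometry and~\eqref{eq:tail},
\begin{equation}
\label{eq:projection}
\E\big[\norm{(I-P_N)X(r)}^2\big]\le\norm{(I-P_N)x}^2+\sum_{j>N}\frac1{2\kappa\lambda_j}\lesssim d_N^2,\qquad r\in[0,T].
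\end{equation}
Lemma~\ref{lem:ito} applies to $Y=P_NX$ with $R=P_NQ(X)|_{V_N}$. We combine it with~\eqref{eq:schatten}, \eqref{eq:QN-error}, \eqref{eq:projection} and Theorem~\ref{thm:schauder}. For $f\in\cC_b^\infty(V_N)$ and $0\le s<t\le T$, this gives
\begin{equation*}
\E\big|\E[f(P_NX(t))\,|\,\cF_s]-\cP^N_{t-s}f(P_NX(s))\big|\lesssim[f]_\alpha\,d_N^\alpha\int_s^t(t-r)^{\eta-1}\dd r\lesssim[f]_\alpha\,d_N^\alpha.
\end{equation*}
If $f$ is bounded and $\alpha$-H\"older continuous on $H$, its restriction to $V_N$ is the uniform limit of its mollifications, whose seminorms are at most $[f]_\alpha$. Using~\eqref{eq:projection} once more, we conclude that for such $f$,
\begin{equation}
\label{eq:conditional}
\E\big|\E[f(X(t))\,|\,\cF_s]-\cP^N_{t-s}f(P_NX(s))\big|\lesssim[f]_\alpha\,d_N^\alpha.
\end{equation}
The case $s=0$ is the stated error bound.
\end{proofpart}

\begin{proofpart}
Let $0=s_0<s_1<\dots<s_{k+1}\le T$ and let $\Phi$ be a bounded Borel function on $H^{k+1}$. Since $d_N\to0$, it follows from~\eqref{eq:conditional} that
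\begin{align*}
&\E\big[\Phi(X(s_0),\dots,X(s_k))f(X(s_{k+1}))\big]\\
&\qquad=\lim_{N\to\infty}\E\big[\Phi(X(s_0),\dots,X(s_k))\,\cP^N_{s_{k+1}-s_k}f(P_NX(s_k))\big].
\end{align*}
The semigroups $\cP^N$ do not depend on the solution, and bounded H\"older functions determine finite measures on $H$. By induction on $k$, all weak solutions have the same finite-dimensional distributions, and hence the same law.

For existence, note that $X_N^{P_Nx}+(I-P_N)S(\cdot)x$ solves~\eqref{eq:spde} with the covariance $Q_N(P_N\cdot)P_N$. By~\eqref{eq:QN-error}, Proposition~\ref{prop:compactness} applies to this sequence.
\end{proofpart}

\begin{proofpart}
Let $X$ be a weak solution with drift $F$. Since $Q^{-1/2}F$ is bounded, Girsanov's theorem \cite[Chapter~10]{DPZ14} provides an equivalent measure $\tilde\IP$ under which $\tilde W:=W+\int_0^\cdot Q(X)^{-1/2}F(X)\dd s$ is a cylindrical Wiener process. Under $\tilde\IP$, the process $X$ solves the equation without drift, so its law is the one found above. Moreover,
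\begin{equation*}
\frac{\mathrm{d}\IP}{\mathrm{d}\tilde\IP}=\exp\Big(\int_0^T\inpro{Q(X)^{-1}F(X)}{\mathrm{d}M}-\frac12\int_0^T\norm{Q(X)^{-\frac12}F(X)}^2\dd s\Big),
\end{equation*}
where the cylindrical martingale $M:=\int_0^\cdot Q(X)^{1/2}\dd\tilde W$ has the coordinates
\begin{equation}
\label{eq:coordinates}
M_j(t)=\inpro{X(t)-x}{e_j}+\lambda_j\int_0^t\inpro{X(s)}{e_j}\dd s.
\end{equation}
These are functionals of $X$. The joint law of $X$ and the density under $\tilde\IP$ is therefore uniquely determined, and so is the law of $X$ under $\IP$. The reverse change of measure gives existence.\qedhere
\end{proofpart}
\end{proof}

\begin{remark}
Let $F=0$. By the error bound, the first estimate of Theorem~\ref{thm:schauder} passes to the limit. The laws at time $t$ of the solutions started at $x$ and $y$ are therefore within $Ct^{-1/2}\norm{x-y}$ of each other in total variation. In particular, the equation has the strong Feller property.
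\end{remark}

\section{Nonuniqueness below the critical exponent}
\label{sec:nonuniqueness}

In this section we show that the exponent in Theorem~\ref{thm:uniqueness} cannot be lowered. We group the modes into dyadic blocks. The norm of a block of $2^n$ modes reveals any change of its noise intensity that is much larger than $2^{-n/2}$. We let each block copy the sign of this change from the next, finer block. Either sign can then arrive from infinitely high frequencies in arbitrarily short time.

\begin{theorem}
\label{thm:nonuniqueness}
Suppose that $\lambda_j\asymp j^{1/\nu}$ for some $\nu\in(0,1)$. Let $q\in(2,\infty]$, $0<\alpha<\nu(1-2/q)$ and $\epsilon\in(0,1/2]$. Then there is a mapping $Q\colon H\to\Sigma^+(H)$ with
\begin{equation*}
\norm[\cL(H)]{Q(x)-I}\le\epsilon,\qquad\norm[\cL_q]{Q(x)-Q(y)}\le\epsilon\norm{x-y}^\alpha,\qquad x,y\in H,
\end{equation*}
such that for every $x\in H$, equation~\eqref{eq:spde} with $F=0$ has two weak solutions $X^+$ and $X^-$ for which the laws of $X^+(t)$ and $X^-(t)$ are mutually singular for all $t\in(0,T]$.
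\end{theorem}
\begin{proof}
We define $Q$ in Part~1, bound the fluctuations of the blocks in Part~2, and construct the solutions in Part~3. Constants do not depend on the indices $n$ and $k$ below.

\begin{proofpart}
For $n\ge0$, let $\Pi_n$ now denote the projection onto the span of $\{e_j:j\in I_n\}$, where $I_n:=\{2^n,\dots,2^{n+1}-1\}$, and set
\begin{equation*}
r_n^2:=\sum_{j\in I_n}\frac1{2\lambda_j}\asymp2^{-n\frac{1-\nu}\nu}.
\end{equation*}
Choose $\beta\in(0,1/2)$ such that
\begin{equation*}
\omega:=\beta(1-\alpha)-\frac1q-\frac{\alpha(1-\nu)}{2\nu}>0.
\end{equation*}
This is possible since the expression equals $(\alpha_*-\alpha)/(2\nu)$ at $\beta=1/2$. For $\delta\in(0,\epsilon]$, let $\delta_n:=\delta2^{-\beta n}$. With $\chi(s):=\max(-1,\min(s,1))$, we define
\begin{equation}
\label{eq:counterexample}
\chi_n(x):=\chi\Big(\frac8{\delta_n}\Big(\frac{\norm{\Pi_nx}}{r_n}-1\Big)\Big),\qquad Q(x):=\sum_{n=0}^\infty\big(1+\delta_n\chi_{n+1}(x)\big)\Pi_n.
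\end{equation}
Clearly $\norm[\cL(H)]{Q(x)-I}\le\delta$. Since $|\chi_n(x)-\chi_n(y)|\le8(\norm{x-y}/(\delta_nr_n))^\alpha$ and $\norm[\cL_q]{\Pi_n}=2^{n/q}$,
\begin{equation*}
\frac{\norm[\cL_q]{Q(x)-Q(y)}}{\norm{x-y}^\alpha}\le8\sum_{n=0}^\infty\delta_n2^{\frac nq}(\delta_{n+1}r_{n+1})^{-\alpha}\le C\delta^{1-\alpha}\sum_{n=0}^\infty2^{-\omega n},
\end{equation*}
with $C$ independent of $\delta$. We fix $\delta$ so small that this is at most $\epsilon$.
\end{proofpart}

\begin{proofpart}
Let $W$ be a two-sided cylindrical Wiener process and let $\Xi(t):=\int_{-\infty}^tS(t-s)\dd W(s)$. The process $Y_n(t):=r_n^{-2}\norm{\Pi_n\Xi(t)}^2-1$ is centered and stationary, with
\begin{equation*}
\E[Y_n(t)Y_n(s)]=r_n^{-4}\sum_{j\in I_n}\frac{e^{-2\lambda_j|t-s|}}{2\lambda_j^2}.
\end{equation*}
Thus $\E[Y_n(t)^2]\lesssim2^{-n}$ and $\E[|Y_n(t)-Y_n(s)|^2]\lesssim2^{-n}2^{n/\nu}|t-s|$. These random variables belong to the second Wiener chaos, on which all $L^a(\Omega)$ norms are equivalent. We cover $[0,T]$ by intervals of length $2^{-n/\nu}$ and apply Kolmogorov's continuity theorem on each. For every $a>2$, this gives
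\begin{equation*}
\E\Big[\sup_{t\in[0,T]}|Y_n(t)|^a\Big]\le C_a2^{\frac n\nu}2^{-\frac{an}2}.
\end{equation*}
Since $\beta<1/2$ and $|\norm{\Pi_n\Xi(t)}/r_n-1|\le|Y_n(t)|$, Markov's inequality with a large $a$ shows that
\begin{equation}
\label{eq:bad-1}
\IP\Big(\sup_{t\in[0,T]}\Big|\frac{\norm{\Pi_n\Xi(t)}}{r_n}-1\Big|>\frac{\delta_n}{20}\Big)\lesssim2^{-n}.
\end{equation}
\end{proofpart}

\begin{proofpart}
Fix $x\in H$ and a sign $\pm$. For $k\in\N$, let $Q^\pm_k$ be obtained from~\eqref{eq:counterexample} by replacing $\chi_{n+1}$ with the constant $\pm1$ for all $n\ge k$. The equation with covariance $Q_k^\pm$ has a solution $X_k^\pm$ driven by $W$. Indeed, the blocks $n\ge k$ are Ornstein--Uhlenbeck processes, and each remaining block is a stochastic convolution whose integrand depends on the next block only. Moreover, $\sup_{k,t}\E[\norm{X_k^\pm(t)}^2]<\infty$.

Let $t_n:=\sum_{i\ge n}i^2/\lambda_{2^i}$, which tends to zero as $n\to\infty$. Consider $1\le n\le k$ with $t_n<T$ and set
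\begin{equation*}
R_n(t):=\Pi_n\big(X_k^\pm(t)-(1\pm\delta_n)^{\frac12}\Xi(t)\big).
\end{equation*}
Since $\delta_nr_n$ decays only exponentially in $n$, Chebyshev's inequality gives
\begin{equation}
\label{eq:bad-2}
\IP\Big(e^{-n^2}\norm{R_n(t_{n+1})}>\frac{\delta_nr_n}{20}\Big)\lesssim e^{-2n^2}(\delta_nr_n)^{-2}\lesssim2^{-n}.
\end{equation}

Let $E_n$ be the event that $Q_k^\pm(X_k^\pm(t))\Pi_n=(1\pm\delta_n)\Pi_n$ for all $t\in[t_{n+1},T]$. Then $\IP(E_k)=1$. By the local property of the It\^o integral, almost surely on $E_n$, we have $R_n(t)=S(t-t_{n+1})R_n(t_{n+1})$ for $t\in[t_{n+1},T]$. Hence $\norm{R_n(t)}\le e^{-n^2}\norm{R_n(t_{n+1})}$ for $t\in[t_n,T]$. If, in addition, neither of the events in~\eqref{eq:bad-1} and~\eqref{eq:bad-2} occurs, then
\begin{equation*}
\Big|\frac{\norm{\Pi_nX_k^\pm(t)}}{r_n}-(1\pm\delta_n)^{\frac12}\Big|\le\frac{3\delta_n}{20},\qquad t\in[t_n,T].
\end{equation*}
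Since $\pm((1\pm\delta_n)^{1/2}-1)\ge\delta_n/3$ and $1/3-3/20>1/8$, this implies that $\chi_n(X_k^\pm(t))=\pm1$ for all $t\in[t_n,T]$, which is the event $E_{n-1}$. Thus $\IP(E_n\setminus E_{n-1})\lesssim2^{-n}$, and summation over the blocks from $n$ to $k$ gives
\begin{equation}
\label{eq:sign}
\IP\big(\chi_n(X_k^\pm(t))=\pm1\big)\ge1-C2^{-n},\qquad t\in[t_n,T].
\end{equation}

We have $\sup_{z\in H}\norm[\cL(H)]{Q_k^\pm(z)-Q(z)}\le2\delta_k\to0$. By Proposition~\ref{prop:compactness}, a subsequence of $(X_k^\pm)_{k=1}^\infty$ converges in law to a weak solution $X^\pm$ with covariance $Q$. The set $\{\chi_n=\pm1\}$ is closed in $H$, so~\eqref{eq:sign} holds for $X^\pm$ as well. For fixed $t>0$, the probability of the set $\{\chi_n=1\}$ therefore tends to one under the law of $X^+(t)$ and to zero under the law of $X^-(t)$, as $n\to\infty$. These laws are thus mutually singular.\qedhere
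\end{proofpart}
\end{proof}

\begin{remark}
For the heat equation on an interval, Theorems~\ref{thm:uniqueness} and~\ref{thm:nonuniqueness} show that $1/2$ is the critical exponent in~\eqref{eq:holder-intro}. The covariance~\eqref{eq:counterexample} is diagonal in the eigenbasis of $A$, so the threshold is the same for diagonal systems. It is not a multiplication operator, and we make no claim of sharpness within that smaller class.
\end{remark}

\appendix
\section{}

The following form of the compactness method is standard, see \cite{GG94} and \cite[Chapter~8]{DPZ14}. We include the argument because we apply it to a sequence of different covariances.

\begin{proposition}
\label{prop:compactness}
Let Assumptions~\ref{ass:A} and~\ref{ass:Q} hold and let $x\in H$. Let $Q^{(k)}\colon H\to\Sigma^+(H)$, $k\in\N$, be continuous and uniformly bounded. Suppose that $\inpro{Q^{(k)}(\cdot)e_i}{e_j}\to\inpro{Q(\cdot)e_i}{e_j}$ uniformly on compact sets, for all $i,j$. Let $X_k$ be a weak solution of~\eqref{eq:spde} with $F=0$ and covariance $Q^{(k)}$. Then the laws of $(X_k)_{k=1}^\infty$ are tight on $\cC([0,T],H)$, and every limit point is the law of a weak solution with $F=0$ and covariance $Q$.
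\end{proposition}
\begin{proof}
Let $\rho>0$ satisfy $1-2\rho>\nu$ and set $J_k:=X_k-S(\cdot)x$. By the Burkholder--Davis--Gundy inequality and~\eqref{eq:tail}, we have for every $a\ge2$ that
\begin{equation*}
\E\big[\norm{A^{\frac\rho2}(J_k(t)-J_k(s))}^a\big]^{\frac2a}\lesssim\sum_{j=1}^\infty\lambda_j^\rho\min(|t-s|,\lambda_j^{-1})\le|t-s|^\rho\sum_{j=1}^\infty\lambda_j^{2\rho-1}\lesssim|t-s|^\rho,
\end{equation*}
uniformly in $k$. Since $A^{-\rho/2}$ is compact, tightness follows from the theorems of Kolmogorov and Arzel\`a--Ascoli.

For $X_k$, the processes~\eqref{eq:coordinates} are continuous martingales with quadratic covariations $\int_0^\cdot\inpro{Q^{(k)}(X_k)e_i}{e_j}\dd s$, so each of their moments is bounded uniformly in $k$. If $X$ is a limit in law, the corresponding processes $M_j$ are therefore martingales in the filtration of $X$, with covariations $\int_0^\cdot\inpro{Q(X)e_i}{e_j}\dd s$. They define a cylindrical martingale $M$. By L\'evy's characterization, $W:=\int_0^\cdot Q(X)^{-1/2}\dd M$ is a cylindrical Wiener process, and $M=\int_0^\cdot Q(X)^{1/2}\dd W$. Variation of constants in each coordinate shows that $X$ is a weak solution.
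\end{proof}

\end{document}
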